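\documentclass[11pt,a4paper]{article}

\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{example}{Example}

\newcommand{\FOMC}{\mathrm{FOMC}}
\newcommand{\UFOMC}{\mathrm{UFOMC}}
\newcommand{\PPone}{\#\mathrm{P}_1}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\MSO}{\mathrm{MSO}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\bK}{\mathbf K}
\newcommand{\bv}{\mathbf v}

\title{Unary Functions, Cycle Types, and\\ the Hardness of Counting Unlabeled Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Ku\v{z}elka (2026) proved that labeled model counting is polynomial-time for one-variable counting logic with one unary function, and can be $\PPone$-complete once a second variable is allowed. He asked which finite-variable fragments admit polynomial-time counting up to isomorphism. We strengthen both theorems and answer the question.

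Our main result is that computing the number of unlabeled graphs on $n$ vertices is $\PPone$-hard. Wilf's 1982 conjecture that this number cannot be computed in time polynomial in $n$ is therefore equivalent to $\PPone\not\subseteq\FP$. The same hardness holds for digraphs, binary relations, oriented graphs and tournaments. It follows that unlabeled model counting is hard already with one variable and one binary relation, and that labeled model counting is $\PPone$-complete for the single equality-free axiom
\[
\forall x\forall y:\bigl(E(x,y)\Leftrightarrow E(f(x),f(y))\bigr).
\]

On the positive side, we extend the labeled algorithm from one variable to monadic second-order logic with one unary function, provided that each atom of a non-unary relation symbol contains only one variable. If all relation symbols are unary, the unlabeled count is polynomial-time computable as well.
\end{abstract}

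\section{Introduction}\label{sec:intro}

How hard is it to count graphs? With labeled vertices the answer is $2^{\binom n2}$. Up to isomorphism, P\'olya theory expresses the number $u_n$ of graphs as a sum over the partitions of $n$, and this sum has $e^{\Theta(\sqrt n)}$ terms. \citet{wilf1982} conjectured that no algorithm computes $u_n$ in time polynomial in $n$. \citet[Conjecture~1.1]{pak2018} restated the conjecture and expressed doubt that it is true. To our knowledge, no hardness result for this sequence has been proved.

Model counting places the question in a general setting. A fixed sentence $\varphi$ has $\FOMC(\varphi,n)$ models on the domain $[n]=\{1,\dots,n\}$, and these fall into $\UFOMC(\varphi,n)$ isomorphism classes. The labeled count is polynomial-time computable throughout relational two-variable logic, even with counting quantifiers \citep{vandenbroeck2014,kuzelka2021}. It can be $\PPone$-complete with three variables \citep{beame2015}.

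\citet{kuzelka2026} studied the effect of a unary function symbol $f$. He showed that labeled counting is polynomial-time for the one-variable counting logic $\mathrm C^1_=[f]$, and constructed a sentence of $\mathrm{FO}^2_=[f]$ that simulates a Turing machine and has a $\PPone$-complete count. He also reduced unlabeled counting to labeled counting. The main question left open there is which finite-variable fragments have polynomial-time unlabeled counts.

We move both sides of this boundary. On the tractable side, the number of variables turns out not to matter by itself. Full monadic second-order logic over $f$ is tractable, as long as two different variables never meet in an atom of a relation symbol (Theorem~\ref{thm:mso}).

On the hard side, the sentence does not need to describe a computation at all. Our main result, Theorem~\ref{thm:main}, is that
\[
n\longmapsto u_n\quad\text{is $\PPone$-hard.}
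\]
Hence Wilf's conjecture holds if and only if some function in $\PPone$ is not computable in polynomial time. The theorem also answers Ku\v{z}elka's question: if binary relations are allowed, then no finite-variable fragment has polynomial-time unlabeled counting unless $\PPone\subseteq\FP$. Finally, it replaces the machine-dependent two-variable sentence by one axiom without equality (Theorem~\ref{thm:axiom}).

Section~\ref{sec:background} introduces notation and the Burnside sum. Section~\ref{sec:tractable} states the tractability theorem, Section~\ref{sec:unlabeled} the main theorem, and Section~\ref{sec:axiom} its consequence for labeled counting. Sections~\ref{sec:discussion} and~\ref{sec:related} discuss the results and earlier work. Section~\ref{sec:proofs} contains the proofs of Theorems~\ref{thm:mso} and~\ref{thm:main}.

\section{Background}\label{sec:background}

\subsection{Logics and Reductions}

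Vocabularies are finite and have no constant symbols. We take relation symbols to have positive arity, since nullary ones can be removed by a case distinction. We write $\MSO[f]$ for monadic second-order logic with equality, one unary function symbol $f$, and any relation symbols.

The sentence is always fixed, and $n\geq1$ is given in unary. The class $\PPone$ \citep{valiant1979} contains the functions that count the accepting paths of a nondeterministic polynomial-time machine on input $1^n$, and $\FP$ is the class of polynomial-time computable functions. A function is \emph{$\PPone$-hard} if every function in $\PPone$ can be computed in polynomial time with oracle access to it. Queries are written in unary, answers in binary, and time means bit complexity.

For a first-order sentence $\varphi$, both $\FOMC(\varphi,n)$ and $n!\,\UFOMC(\varphi,n)$ belong to $\PPone$. The latter counts the pairs of a labeled model and one of its automorphisms \citep[Section~4.1]{kuzelka2026}.

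\subsection{Partitions}

A partition $\lambda$ is a finite multiset of positive integers. It has sum $|\lambda|$ and $c(\lambda)$ parts, and we write $\lambda\vdash n$ if $|\lambda|=n$. Unions are multiset unions, and $K^m$ is the partition with $m$ parts equal to $K$. If $\lambda$ has $m_\ell$ parts equal to $\ell$, put $z_\lambda=\prod_\ell \ell^{m_\ell}m_\ell!$. There are $|\lambda|!/z_\lambda$ permutations of cycle type $\lambda$, so $z_\lambda$ divides $|\lambda|!$ and $\sum_{\lambda\vdash n}1/z_\lambda=1$. Define
\[
\ip\lambda\mu=\sum_{i,j}\gcd(\lambda_i,\mu_j),
\qquad
S_K(\lambda)=\sum_i\gcd(K,\lambda_i).
\]
Both are additive under unions, and $S_1(\lambda)=c(\lambda)$.

\subsection{Pair Structures and the Burnside Sum}

Fix $w\geq1$ vertex states and $q\geq2$ pair states. Fix also an involution of the pair states, called reversal, and let $s$ be its number of fixed points. A \emph{$(w,q,s)$-structure} assigns a vertex state to each element and a pair state to each ordered pair of distinct elements, so that the state of $(y,x)$ is the reversal of the state of $(x,y)$. The classical cases are
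\[
\begin{array}{c|c|c|c|c}
\text{graphs}&\text{loopless digraphs}&\text{binary relations}&\text{oriented graphs}&\text{tournaments}\\\hline
(1,2,2)&(1,4,2)&(2,4,2)&(1,3,1)&(1,2,0)
\end{array}
\]
Let $U(n)$ be the number of $n$-element $(w,q,s)$-structures up to isomorphism.

Consider the structures fixed by a permutation. Two cycles of lengths $\ell$ and $\ell'$ are joined by $\gcd(\ell,\ell')$ orbits of pairs, each with $q$ possible states. Within a cycle of length $\ell$ there are
\[
h(\ell)=
\begin{cases}
w\,q^{(\ell-1)/2},&\ell\text{ odd},\\
w\,s\,q^{\ell/2-1},&\ell\text{ even}
\end{cases}
\]
choices, where the factor $s$ comes from the antipodal pairs. Burnside's lemma gives the classical formula \citep{harary1973}
\begin{equation}\label{eq:burnside}
U(n)=\sum_{\lambda\vdash n}W(\lambda),
\qquad
W(\lambda)=\frac1{z_\lambda}\prod_i h(\lambda_i)\prod_{i<j}q^{\gcd(\lambda_i,\lambda_j)}.
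\end{equation}
Note that $|\lambda|!\,W(\lambda)$ is a nonnegative integer. Since $\ip\lambda\lambda=|\lambda|+2\sum_{i<j}\gcd(\lambda_i,\lambda_j)$ and $s\leq q$, we have
\begin{align}
W(\lambda)&\leq z_\lambda^{-1}w^{c(\lambda)}q^{\ip\lambda\lambda/2}
&&\text{for all }\lambda,\label{eq:upper}\\
W(\lambda)&=z_\lambda^{-1}w^{c(\lambda)}q^{(\ip\lambda\lambda-c(\lambda))/2}
&&\text{if all parts are odd.}\label{eq:odd}
\end{align}
If $\nu$ has no part equal to $K$, then
\begin{equation}\label{eq:pad}
W(K^m\cup\nu)=W(K^m)\,W(\nu)\,q^{mS_K(\nu)},
\qquad
W(K^m)=\frac{h(K)^m\,q^{K\binom m2}}{K^m\,m!}.
\end{equation}

\section{A Tractable Second-Order Fragment}\label{sec:tractable}

\begin{definition}[Orbit-local sentence]
A sentence of $\MSO[f]$ is \emph{orbit-local} if every atom of a relation symbol $R$ of arity $r\geq2$ has the form $R(f^{e_1}(x),\dots,f^{e_r}(x))$ for a single variable $x$. Equalities, unary atoms and quantifiers are unrestricted.
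\end{definition}

\begin{theorem}[Second-order tractability]\label{thm:mso}
For every fixed orbit-local sentence $\varphi\in\MSO[f]$, the count $\FOMC(\varphi,n)$ is computable in time polynomial in $n$. If all relation symbols are unary, then so is $\UFOMC(\varphi,n)$.
\end{theorem}

Counting quantifiers with constant thresholds are first-order definable, so every sentence of $\mathrm C^1_=[f]$ translates into an orbit-local one. Theorem~\ref{thm:mso} therefore contains Theorem~1 of \citet{kuzelka2026}. The proof, in Section~\ref{sec:proofmso}, uses monadic second-order types of whole subtrees in place of bounded segments of orbits.

\begin{example}
The sentence $\forall x\forall y:(f(x)=f(y)\Rightarrow x=y)$ is orbit-local. It cannot be expressed in $\mathrm C^1_=[f]$, even with auxiliary unary predicates \citep[Appendix~A]{kuzelka2026}, so the extension is strict. One can also say that the functional digraph is connected, that all its cycles are even, or that every element has at most two preimages.
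\end{example}

\section{Unlabeled Counting}\label{sec:unlabeled}

\subsection{Hardness for Graphs}

\begin{theorem}[Unlabeled hardness]\label{thm:main}
For every fixed $(w,q,s)$ with $q\geq2$, the function $n\mapsto U(n)$ is $\PPone$-hard. In particular, this holds for the numbers of unlabeled graphs, loopless digraphs, binary relations, oriented graphs and tournaments.
\end{theorem}

The oracle has only one argument, so the reduction must find a computation among the terms of \eqref{eq:burnside}. It does so in three stages, which are carried out in Section~\ref{sec:proofmain}.

The first stage isolates parts of the sum. For large $M$, the value $U(M)$ is dominated by the identity permutation, and the corrections occupy separate blocks of digits. For graphs, with $(M)_j=M(M-1)\cdots(M-j+1)$,
\[
u_M=\frac{2^{\binom M2}}{M!}\Bigl(1+2(M)_2\,2^{-M}+\bigl(\tfrac{16}3(M)_3+8(M)_4\bigr)2^{-2M}+\cdots\Bigr).
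\]
The displayed corrections come from permutations whose nontrivial cycles have lengths $(2)$, $(3)$ and $(2,2)$. Reading such coefficients restricts the Burnside sum to a prescribed number of cycles. Under that restriction the dominant term is no longer the identity: with $M$ cycles on $KM$ points, it is $K^M$. Expanding again around this term, we can also prescribe $S_K$, and we can repeat this for any fixed number of values of $K$.

The second stage creates colors. We choose integers $K_1,\dots,K_k$ and regard a cycle of length $K_i\ell$ as a cycle of length $\ell$ and color $i$. For suitable $K_i$, the exponent of $q$ determines the value of $\ip\cdot\cdot$ on every pair of color classes.

The third stage uses these values to force the cycle lengths to be consecutive primes and prescribed products of two primes. The primes are the positions of a word, their colors are its letters, and the products enforce constraints between positions. This is enough to check a computation tableau.

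\subsection{Consequences}

\begin{corollary}[Wilf's conjecture]\label{cor:wilf}
The number $u_n$ is computable in time polynomial in $n$ if and only if $\PPone\subseteq\FP$. In particular, Wilf's conjecture is true if $\mathrm E\neq\mathrm{NE}$.
\end{corollary}

\begin{proof}
One direction is Theorem~\ref{thm:main}, and the other holds because $n!\,u_n\in\PPone$. If $\PPone\subseteq\FP$, then every unary language in $\mathrm{NP}$ is in $\mathrm P$. By padding, deterministic and nondeterministic time $2^{O(n)}$ then coincide, that is, $\mathrm E=\mathrm{NE}$ \citep{book1974}.
\end{proof}

\begin{corollary}[Finite-variable fragments]\label{cor:fragments}
Assume $\PPone\not\subseteq\FP$, and let $k,r\geq1$. The function $\UFOMC(\varphi,\cdot)$ is polynomial-time computable for all relational first-order sentences $\varphi$ with at most $k$ variables and arities at most $r$ if and only if $r=1$. The same is true if equality, counting quantifiers, or one unary function symbol are allowed.
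\end{corollary}

\begin{proof}
For $r=1$ apply Theorem~\ref{thm:mso}, conjoining $\forall x:f(x)=x$ if the vocabulary has no function symbol. For $r\geq2$, the models of $\forall x:\neg E(x,x)$ are the loopless digraphs, and Theorem~\ref{thm:main} applies.
\end{proof}

Theorem~\ref{thm:main} also gives a converse to the reduction from unlabeled to labeled counting. For every fixed first-order sentence $\varphi$, both $\FOMC(\varphi,\cdot)$ and $\UFOMC(\varphi,\cdot)$ are computable in polynomial time from the one sequence $(u_n)$.

\section{Hardness with a Single Axiom}\label{sec:axiom}

The hard two-variable sentence of \citet[Theorem~4]{kuzelka2026} uses equality, an order, and predicates for the states and symbols of a machine. His Remark~3 removes equality only when weights are part of the oracle input. None of these ingredients is needed.

\begin{theorem}[Single-axiom hardness]\label{thm:axiom}
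Over the vocabulary $\{E,f\}$, let
\[
\Phi_0:=\forall x\forall y:\bigl(E(x,y)\Leftrightarrow E(f(x),f(y))\bigr).
\]
Then $n\mapsto\FOMC(\Phi_0,n)$ is $\PPone$-complete.
\end{theorem}

\begin{proof}
Fix $f$, and let $C$ be its set of cyclic points. The sentence says that $E$ is constant on each component of the functional digraph of $f\times f$. Each component contains exactly one cycle, and the cyclic points of $f\times f$ form the set $C\times C$. The admissible relations $E$ thus correspond bijectively to the binary relations on $C$ that are invariant under the permutation $f|_C$.

Let $r_k$ be the number of unlabeled binary relations on $k$ points. For a fixed $k$-element set $C$, Burnside's lemma gives $k!\,r_k$ pairs of a permutation and an invariant relation. The rest of $f$ is a forest on $[n]$ with root set $C$, and by Cayley's formula there are $kn^{n-k-1}$ such forests. Hence
\[
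\FOMC(\Phi_0,n)=\sum_{k=1}^n\binom nk\,k\,n^{n-k-1}\,k!\,r_k .
\]
The coefficient of $r_n$ is $n!$. We can therefore recover $r_1,r_2,\dots,r_n$ successively from the first $n$ model counts, and hardness follows from Theorem~\ref{thm:main}. Membership was noted in Section~\ref{sec:background}.
\end{proof}

\section{Discussion}\label{sec:discussion}

The resulting picture is as follows, where ``hard'' means that the fragment contains a sentence with a $\PPone$-hard count.
\[
\begin{array}{l|c|c}
&\text{labeled}&\text{unlabeled}\\\hline
\MSO[f]\text{ with unary relation symbols}&\text{polynomial}&\text{polynomial}\\
\text{orbit-local }\MSO[f]\text{, including }\mathrm C^1_=[f]&\text{polynomial}&\text{hard}\\
\text{relational }\mathrm{FO}^1,\ \mathrm{FO}^2,\ \mathrm C^2&\text{polynomial}&\text{hard}
\end{array}
\]
Theorem~\ref{thm:axiom} shows that orbit-locality cannot be dropped from Theorem~\ref{thm:mso}, even for one universal axiom with two atoms.

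We do not prove Wilf's conjecture unconditionally; by Corollary~\ref{cor:wilf}, such a proof would separate $\#\mathrm P$ from $\FP$. Nor do we decide whether $u_n$ itself belongs to $\PPone$, as asked by \citet[Open Problem~4.1]{pak2024}. This is why Theorem~\ref{thm:main} asserts hardness, while completeness holds for $n!\,u_n$. The reductions have very large polynomial degree. Finally, Corollary~\ref{cor:fragments} classifies fragments, and a classification of individual sentences remains open.

\section{Related Work}\label{sec:related}

The closest work is that of \citet{kuzelka2026}, whose one-variable and two-variable theorems are strengthened by Theorems~\ref{thm:mso} and~\ref{thm:axiom}. The removal of higher arities in Section~\ref{sec:arity} is his argument, adapted to our fragment. We do not improve his theorem on two unary functions. The fixed-sentence hardness results of \citet{beame2015}, and those of \citet{kuang2025} for two linear orders or two acyclic relations, concern labeled counting with sentences designed for the reduction.

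The rest of the proof of Theorem~\ref{thm:mso} combines established tools. \citet{gurevich2003} apply the composition method to one unary function and show that the spectra are eventually periodic. \citet{woods1997} uses generating series to obtain labeled and unlabeled limit laws for such sentences. We use the same viewpoint to compute exact counts.

Wilf's question is discussed by \citet{pak2018} and \citet{klazar2018}. Recent exact enumeration of unlabeled graph classes still evaluates the Burnside sum, for example in time $n^{O(\sqrt n)}$ for chordal graphs \citep{sun2026}. Hardness of orbit counting was known when a group or a graph is part of the input \citep{goldberg1993,goldberg2000}. In Theorem~\ref{thm:main}, the input is only $n$.

The expansion of $u_M$ around the identity permutation is classical \citep{oberschelp1967,wright1969}, and the case $r=1$ of Lemma~\ref{lem:probe} is an algorithmic form of it. Interpolation and the reading of coefficients from digits are standard in counting complexity \citep{valiant1979}, as is the tableau encoding of Section~\ref{sec:finish}. To our knowledge, the repeated expansion around other cycle types, the simulation of colors, and the encoding of words by cycle lengths are new.

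\section{Proofs}\label{sec:proofs}

\subsection{Proof of the Second-Order Tractability Theorem}\label{sec:proofmso}

\subsubsection{Types}

Assume first that all relation symbols are unary. After replacing $f$ by its graph, $\varphi$ is a monadic second-order sentence about vertex-colored digraphs, of some quantifier rank $k$. The \emph{type} of a structure is the set of monadic second-order sentences of rank at most $k$ that it satisfies. We use three standard facts \citep[see][]{makowsky2004}:
\begin{itemize}
\item over a fixed finite relational vocabulary there are finitely many types;
\item the types of two structures determine the type of their disjoint union;
\item if $B$ is obtained from $A$ by defining new relations with fixed quantifier-free formulas, then the type of $A$ determines the type of $B$.
\end{itemize}

A \emph{forest} is a possibly empty colored forest with edges directed towards the roots, which are marked by a unary predicate. A \emph{tree} is a forest with one root. A \emph{chain} is a nonempty sequence of trees in which each root has an edge to the next, with the first and last roots marked by two unary predicates. We use the following operations:
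\begin{itemize}
\item disjoint union of forests or of functional digraphs, and concatenation of chains;
\item $\mathrm{root}_\alpha$, which joins the roots of a forest to a new root of color $\alpha$;
\item $\mathrm{one}$, which regards a tree as a chain of length one;
\item $\mathrm{cl}$, which joins the last root of a chain to the first and erases the marks.
\end{itemize}
Each is a composition of disjoint unions and quantifier-free definitions, with temporary marks distinguishing the summands. Each therefore acts on types. The types of forests and of functional digraphs form two finite commutative monoids, and the types of chains form a finite semigroup. Their tables depend only on $\varphi$ and can be built into the algorithm.

\subsubsection{Generating Functions}

We use power series in $x$ with coefficients in the corresponding semigroup algebras over $\mathbb Q$. Thus there is a basis element $Y^\tau$ for every type $\tau$, and $Y^\tau Y^{\tau'}=Y^{\tau\tau'}$. The operations above are extended linearly.

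In the labeled case, a structure of size $m$ and type $\tau$ has weight $Y^\tau x^m/m!$. Let $T,P,C,G$ count trees, chains of length one, connected functional digraphs, and all functional digraphs. The labeled set and cycle constructions \citep[Chapter~II]{flajolet2009} give
\[
T=x\sum_\alpha\mathrm{root}_\alpha(\exp T),\quad
P=\mathrm{one}(T),\quad
C=\sum_{\ell\geq1}\frac1\ell\,\mathrm{cl}(P^\ell),\quad
G=\exp C .
\]
The factor $1/\ell$ appears because a labeled component with an $\ell$-cycle is the closure of exactly $\ell$ chains.

In the unlabeled case, an isomorphism class has weight $Y^\tau x^m$. Define the linear map $\psi_d(Y^\tau x^m)=Y^{\tau^d}x^{dm}$. Multisets of the objects counted by $H$ are counted by the product of $(1-Y^\tau x^m)^{-1}$ over these objects, which equals $\mathrm{MSet}(H)=\exp\sum_{d\geq1}\psi_d(H)/d$. Hence
\[
T=x\sum_\alpha\mathrm{root}_\alpha(\mathrm{MSet}(T)),\quad
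P=\mathrm{one}(T),\quad
C=\sum_{d,\ell\geq1}\frac{\phi(d)}{d\ell}\,\mathrm{cl}\bigl(\psi_d(P^\ell)\bigr),\quad
G=\mathrm{MSet}(C),
\]
where $\phi$ is Euler's function. To verify the formula for $C$, note that unlabeled components with an $N$-cycle are the rotation classes of sequences of $N$ unlabeled trees. For $N=d\ell$ there are $\phi(d)$ rotations of order $d$, and each fixes exactly the $d$-fold repetitions of sequences of length $\ell$. Rotation does not change the type of the closure, so Burnside's lemma applies to each type separately.

In both cases we compute modulo $x^{n+1}$. The coefficient of $x^m$ in $T$ depends only on earlier coefficients of $T$. The coefficients of $E=\exp H$ satisfy $mE_m=\sum_{i=1}^m iH_iE_{m-i}$, and only terms with $\ell\leq n$ or $d\ell\leq n$ contribute to $C$. The algebras have constant dimension, so polynomially many arithmetic operations suffice. Up to known factorial or integer denominators, the coefficients count colored forests, chains or functional digraphs on at most $n$ vertices, and so they have polynomial bit length. The answer is the sum of the coefficients of $Y^\tau x^n$ in $G$ over the types containing $\varphi$, multiplied by $n!$ in the labeled case.

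\subsubsection{Higher Arities}\label{sec:arity}

It remains to treat the labeled count for a symbol $R$ of arity $r\geq2$. We follow \citet[Section~8.1.7]{kuzelka2026}. By orbit-locality, each $R$-atom is $R(\iota(t))$ for a term $t$ and a map
\[
\iota(y)=(f^{\beta_1}(y),\dots,f^{\beta_r}(y)),\qquad\min_i\beta_i=0 .
\]
Let $\iota_1,\dots,\iota_p$ be the maps that occur. They are injective, because one coordinate is $y$ itself. For a fixed $f$, let $S$ be the union of their images. The \emph{name} of a tuple in $S$ is the pair $(j,y)$, where $j$ is least such that the tuple is in the image of $\iota_j$, and $y$ is its preimage.

The statement that $(j,y)$ is the name of $\iota_i(t)$ is a first-order formula $\chi_{ij}(t,y)$ in $f$ and equality. With fresh unary predicates $P_1,\dots,P_p$, replace $R(\iota_i(t))$ by
\[
\exists y\bigvee_{j=1}^p\bigl(\chi_{ij}(t,y)\wedge P_j(y)\bigr),
\]
and call the result $\varphi'$. Fix $f$, the other relations, and truth values for the tuples in $S$. These values extend to $2^{n^r-|S|}$ interpretations of $R$. Stored at the names, they extend to $2^{pn-|S|}$ interpretations of $P_1,\dots,P_p$. Each atom agrees with its replacement under all these extensions, so
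\[
\FOMC(\varphi,n)=2^{n^r-pn}\,\FOMC(\varphi',n).
\]
Eliminating the higher-arity symbols one at a time proves Theorem~\ref{thm:mso}.\qed

\subsection{Proof of the Unlabeled Hardness Theorem}\label{sec:proofmain}

Throughout this subsection $(w,q,s)$ is fixed, and all algorithms have oracle access to $U$.

\subsubsection{Probing the Burnside Sum}

A \emph{probe list} is a tuple $\bK=(K_1,\dots,K_r)$ of distinct positive integers such that $h(K_i)>0$ for all $i$, and $K_1=1$ if $r\geq1$. For $b\in\mathbb Z$ and $\bv\in\mathbb Z^r$, let $Z_{\bK}(b,\bv)$ be the sum of $W(\lambda)$ over all $\lambda\vdash b$ that have no part in $\bK$ and satisfy
\[
S_{K_i}(\lambda)=v_i\qquad(1\leq i\leq r).
\]
An empty sum is zero, and the empty partition has weight $1$.

\begin{lemma}[Probes]\label{lem:probe}
For every fixed $r$, the value $Z_{\bK}(b,\bv)$ for a probe list of length $r$ is computable in time polynomial in $b+K_1+\dots+K_r$.
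\end{lemma}

\begin{proof}
We use induction on $r$. For $r=0$ the value is $U(b)$. For $r\geq1$, write $\bK=(\bK',K)$ and $\bv=(\bv',v)$. We may assume $0\leq v_i\leq b$ for all $i$, since otherwise the sum is empty. Let $n$ be the maximum of $b,K_1,\dots,K_r$ and a constant that depends only on $(w,q,s)$ and is large enough for the estimates below. Put
\[
j_0=\begin{cases}b,&r=1,\\ v_1,&r>1,\end{cases}
\qquad
\delta_0=Kj_0-v,\qquad
\beta=b-Kj_0,\qquad
J=n^3,
\]
and let $\boldsymbol\gamma=(\gcd(K_i,K))_{i<r}$. Every partition in the desired sum has $S_K(\lambda)\leq Kc(\lambda)\leq Kj_0$, so we may assume $\delta_0\geq0$. Then $\delta_0\leq n^2$, $|\beta|\leq n^2$ and $j_0\leq J$. For each integer $M$ with $n^9\leq M\leq n^9+J$, use the induction hypothesis to compute
\[
F(M)=Z_{\bK'}\bigl(KM+\beta,\ \bv'+(M-j_0)\boldsymbol\gamma\bigr).
\]

\emph{The expansion.} Write a partition contributing to $F(M)$ as $\lambda=K^{M-j}\cup\nu$, where $\nu$ has no part $K$. Then $\nu$ has no part in $\bK$, its size is $Kj+\beta$, and its first $r-1$ probe values are $\bv'+(j-j_0)\boldsymbol\gamma$. Conversely, every such $\nu$ occurs when $j\leq M$.

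If $r=1$, then $K=1$ and $\beta=0$, so $j=|\nu|$. If $r>1$, the first probe gives $j=c(\nu)$. In both cases $j\geq0$, and $\delta:=Kj-S_K(\nu)$ lies between $0$ and $Kj$. From \eqref{eq:pad} and the identity $\binom{M-j}2-\binom M2=\binom{j+1}2-jM$ we obtain
\[
\frac{W(\lambda)}{W(K^M)}=(M)_j\,q^{-M\delta}\,\kappa_{j,\delta}\,W(\nu),
\qquad
\kappa_{j,\delta}=\Bigl(\frac K{h(K)}\Bigr)^{j}q^{K\binom{j+1}2-j(Kj-\delta)} .
\]
Define
\[
A_{j,\delta}=\kappa_{j,\delta}\,Z_{\bK}\bigl(Kj+\beta,\ (\bv'+(j-j_0)\boldsymbol\gamma,\ Kj-\delta)\bigr),
\qquad
P_\delta(M)=\sum_{j=0}^JA_{j,\delta}\,(M)_j .
\]
The numbers $A_{j,\delta}$ do not depend on $M$, and
\begin{equation}\label{eq:expansion}
\frac{F(M)}{W(K^M)}=\sum_{\delta\geq0}P_\delta(M)\,q^{-M\delta}+\varepsilon(M),
\end{equation}
where $\varepsilon(M)\geq0$ collects the terms with $j>J$. Since $A_{j_0,\delta_0}=\kappa_{j_0,\delta_0}Z_{\bK}(b,\bv)$, it suffices to find the polynomial $P_{\delta_0}$.

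\emph{The tail.} We claim that every $\lambda$ contributing to $F(M)$ satisfies
\begin{equation}\label{eq:deficit}
c(\lambda)\leq M,
\qquad
\ip\lambda\lambda\leq KM^2+M|\beta|-jM/4 .
\end{equation}
If $r=1$, then all parts of $\nu$ are at least $2$. Thus $c(\lambda)\leq M-j/2$ and $\ip\lambda\lambda\leq c(\lambda)|\lambda|\leq M^2-jM/2$. If $r>1$, then $c(\lambda)=M$. Using $\gcd(x,y)\leq(x+y-|x-y|)/2$ and the triangle inequality,
\[
\ip\lambda\lambda
\leq M|\lambda|-\frac12\sum_{i,i'}|\lambda_i-\lambda_{i'}|
\leq M(KM+\beta)-\frac12\sum_i\bigl|M(\lambda_i-K)-\beta\bigr| .
\]
Each of the $j$ parts different from $K$ contributes at least $M-|\beta|\geq M/2$ to the last sum. This proves \eqref{eq:deficit}.

Since $h(K)>0$, we have $h(K)\geq wq^{K/2-1}$, and hence
\[
W(K^M)\geq w^Mq^{KM^2/2-M}(KM)^{-M}.
\]
Combine this with \eqref{eq:upper}, \eqref{eq:deficit} and $\sum_{\lambda\vdash KM+\beta}1/z_\lambda=1$. We get
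\begin{equation}\label{eq:tail}
\varepsilon(M)\leq q^{M(\log_2(KM)+1+|\beta|/2-J/8)}\leq q^{-M(\delta_0+1)},
\end{equation}
where the last step uses $J=n^3$, $|\beta|,\delta_0\leq n^2$ and $\log_2(KM)=O(\log n)$.

\emph{Reading the digits.} For $j\leq J$ we have $Kj+\beta\leq2n^4$. Therefore
\[
Q=(2n^4)!\;h(K)^J\,q^{KJ^2}
\]
is a common denominator of all $A_{j,\delta}$ with $j\leq J$. The $Z$-value in $A_{j,\delta}$ is at most the number of labeled structures on $2n^4$ points, which is $2^{O(n^8)}$. For nonzero $A_{j,\delta}$, each of $Q$, $\kappa_{j,\delta}$ and $(M)_j$ is at most $2^{O(n^7)}$. Since $M\geq n^9$, it follows that $Q$ and all $QP_\delta(M)$ are nonnegative integers not exceeding $q^M/4$.

Multiply \eqref{eq:expansion} by $Qq^{M\delta_0}$. The terms with $\delta<\delta_0$ become integer multiples of $q^M$. The terms with $\delta>\delta_0$ add up to at most $1/2$, and by \eqref{eq:tail} the tail contributes at most $1/4$. Hence
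\[
QP_{\delta_0}(M)=\Bigl\lfloor Qq^{M\delta_0}\frac{F(M)}{W(K^M)}\Bigr\rfloor\bmod q^M .
\]
We now know $J+1$ values of the polynomial $P_{\delta_0}$, whose degree is at most $J$. Interpolation in the basis $(M)_0,\dots,(M)_J$ yields $A_{j_0,\delta_0}$. The procedure makes $J+1$ recursive calls of size $O(n^{10})$ and uses numbers of polynomial bit length. The recursion depth $r$ is fixed, so the total time is polynomial.
\end{proof}

\subsubsection{Simulating Colors}

A \emph{$k$-colored partition} is a tuple $(\mu^1,\dots,\mu^k)$ of possibly empty partitions whose parts are all odd and at least $3$. Its \emph{signature} consists of the numbers
\[
c_i=c(\mu^i),\qquad b_i=|\mu^i|,\qquad g_{ij}=\ip{\mu^i}{\mu^j}\quad(i\leq j).
\]
For a tuple $D$ of such numbers, let $C(D)$ be the sum of $\prod_i1/z_{\mu^i}$ over all $k$-colored partitions with signature $D$. If $\sum_ib_i\leq B$, then all entries of a signature are at most $B^2$. For fixed $k$ there are thus only polynomially many candidates $D$.

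\begin{lemma}[Colors]\label{lem:colors}
For every fixed $k\geq2$, all values $C(D)$ with $\sum_ib_i\leq B$ are computable in time polynomial in $B$.
\end{lemma}

\begin{proof}
\emph{Choice of multipliers.} Put $R=2^{k+1}B^2$. We choose an integer $X>R$ and distinct primes $\rho_{ij}\in(X,2X]$ for $1\leq i\leq j\leq k$. Setting $\rho_{ji}=\rho_{ij}$, we define
\[
K_i=\prod_{j=1}^k\rho_{ij}.
\]
Then $X^k<K_i\leq(2X)^k$, and $\gcd(K_i,K_j)=\rho_{ij}$ for $i\neq j$. We require that
\begin{equation}\label{eq:generic}
\Bigl|\sum_{i\leq j}y_{ij}\gcd(K_i,K_j)\Bigr|>R
\quad\text{for all nonzero integer vectors $y$ with all }|y_{ij}|\leq R .
\end{equation}

Such primes can be found in polynomial time. Regard the $\rho_{ij}$ with $i\leq j$ as variables. Since $k\geq2$, the expressions $\rho_{ij}$ for $i<j$ and $K_1,\dots,K_k$ are distinct nonconstant monomials. So \eqref{eq:generic} and the distinctness of the primes say that polynomially many nonzero polynomials of degree at most $k$ do not vanish. Their product has degree $\Delta=B^{O(1)}$. By Chebyshev's estimates, there is $X>R$ with $X=B^{O(1)}$ such that $(X,2X]$ contains more than $\Delta$ primes. A nonzero polynomial of degree $\Delta$ cannot vanish on all tuples from a set with more than $\Delta$ elements. Exhaustive search therefore finds a suitable tuple.

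\emph{The sum to be computed.} Fix integers $0\leq c_i\leq b_i$ with $\sum_ib_i\leq B$, and put $c=\sum_ic_i$ and $b=\sum_iK_ib_i$. Let $\mathcal L$ be the set of partitions of $b$ that have $c$ parts, all odd and none in $\{1,K_1,\dots,K_k\}$, and that satisfy
\[
\lfloor S_{K_i}(\lambda)/K_i\rfloor=c_i\qquad(1\leq i\leq k).
\]
Lemma~\ref{lem:probe} computes $\sum_{\lambda\in\mathcal L}W(\lambda)$ in polynomial time. If $s>0$, use the probe list $(1,2,K_1,\dots,K_k)$ with $S_1=S_2=c$, which forces all parts to be odd. Then sum over the polynomially many allowed values of $S_{K_1},\dots,S_{K_k}$. If $s=0$, omit the probe $2$, since partitions with an even part then have weight zero.

\emph{The structure of $\mathcal L$.} Let $\lambda\vdash b$ have $c$ parts. A part not divisible by $K_i$ contributes less than $K_i/X$ to $S_{K_i}(\lambda)$, and $c<X$. Hence $\lfloor S_{K_i}(\lambda)/K_i\rfloor$ is the number of parts divisible by $K_i$. Moreover, no part is divisible by both $K_i$ and $K_j$ with $i\neq j$, because
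\[
\mathrm{lcm}(K_i,K_j)>X^{2k-1}\geq X^{k+1}>(2X)^kB\geq b .
\]
For $\lambda\in\mathcal L$, each part is therefore divisible by exactly one $K_i$. Thus
\begin{equation}\label{eq:scaled}
\lambda=K_1\mu^1\cup\dots\cup K_k\mu^k
\end{equation}
for a unique $k$-colored partition with $c(\mu^i)=c_i$, where $K_i\mu^i$ means that every part is multiplied by $K_i$. We have $|\mu^i|\leq b/X^k\leq2^kB\leq R$ and $\sum_iK_i(|\mu^i|-b_i)=0$. Condition \eqref{eq:generic}, applied to a vector supported on the diagonal, gives $|\mu^i|=b_i$. Conversely, by the same two observations on divisibility, \eqref{eq:scaled} maps every $k$-colored partition with these $c_i$ and $b_i$ into $\mathcal L$.

\emph{Reading the digits.} Parts $\ell,\ell'$ of the colored partition are smaller than $X$, and hence coprime to every $K_i$. So $\gcd(K_i\ell,K_j\ell')=\gcd(K_i,K_j)\gcd(\ell,\ell')$, and
\[
\ip\lambda\lambda=\Gamma(g):=\sum_iK_ig_{ii}+2\sum_{i<j}\rho_{ij}g_{ij},
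\qquad
z_\lambda=\prod_iK_i^{c_i}z_{\mu^i}.
\]
By \eqref{eq:odd},
\[
B!\,w^{-c}\prod_iK_i^{c_i}\sum_{\lambda\in\mathcal L}W(\lambda)
=\sum_g B!\,C\bigl((c_i),(b_i),g\bigr)\,q^{(\Gamma(g)-c)/2},
\]
where $g$ ranges over the vectors with entries in $\{0,\dots,B^2\}$. If $(\Gamma(g)-c)/2$ is not a nonnegative integer, the corresponding coefficient is zero.

Each $B!\,C(D)$ is an integer, because $\prod_iz_{\mu^i}$ divides $B!$. It is at most $B!<q^{B^2}$, because $C(D)\leq\prod_i\sum_{\mu\vdash b_i}1/z_\mu=1$. By \eqref{eq:generic}, the exponents belonging to different vectors $g$ differ by more than $R/2\geq B^2$. The coefficients thus occupy disjoint blocks of base-$q$ digits at known positions, and can be read off.
\end{proof}

\subsubsection{Words from Primes}

Fix a finite nonempty alphabet $\Sigma$ and an integer $d$. A \emph{word system} consists of a length $L$ and at most $d$ constraints $e=(I,\tau,H)$. Here $I\subseteq[L]$ is a nonempty interval, $\tau\geq0$ is a shift with $I+\tau\subseteq[L]$, and $H\subseteq\Sigma^2$. A \emph{solution} is a word $a_1\cdots a_L\in\Sigma^L$ such that, for every constraint,
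\[
(a_i,a_{i+\tau})\in H\qquad\text{for all }i\in I .
\]

\begin{lemma}[Words]\label{lem:words}
For fixed $\Sigma$ and $d$, the number of solutions of a word system is computable in time polynomial in $L$.
\end{lemma}

\begin{proof}
Add the constraint $([L],0,\{(a,a):a\in\Sigma\})$, which does not change the solutions. Let $\pi_1<\pi_2<\cdots$ be the odd primes. Since $j<\pi_j=O(j\log j)$, we can find $N=O(L^2)$ with $N\geq1$ and
\begin{equation}\label{eq:window}
\pi_{N+1}^3>L\,\pi_{N+2L}^2 .
\end{equation}
Position $i\in[L]$ is represented by a \emph{left} prime $p_i=\pi_{N+i}$ and a \emph{right} prime $p'_i=\pi_{N+2L+1-i}$, so that
\[
p_1<\dots<p_L<p'_L<\dots<p'_1 .
\]
For a constraint $e=(I,\tau,H)$, put $T_e=\{p_i:i\in I\}\cup\{p'_{i+\tau}:i\in I\}$. Cut the list $\pi_1,\dots,\pi_{N+2L}$ into $O(d)$ consecutive blocks such that the first block is $\{\pi_1,\dots,\pi_N\}$, every other block has only left primes or only right primes, and each $T_e$ is a union of blocks.

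We use one color for the first block, a color $(A,a)$ for every other block $A$ and letter $a$, and a color $(e,a,a')$ for every constraint $e=(I,\tau,H)$ and pair $(a,a')\in H$. The number of colors is bounded in terms of $\Sigma$ and $d$. In a colored partition, let $\mu_A$ be the union of the classes belonging to the block $A$, and let $\mu_e$ be the union of the classes belonging to $e$. Call the colored partition \emph{good} if the following hold.
\begin{enumerate}
\item[(a)] The parts of $\bigcup_A\mu_A$ are pairwise coprime. For every block $A$, we have $c(\mu_A)=\#A$ and $|\mu_A|=\sum_{p\in A}p$.
\item[(b)] For every constraint $e=(I,\tau,H)$, the parts of $\mu_e$ are pairwise coprime, and
\[
c(\mu_e)=\#I,\qquad
|\mu_e|=\sum_{i\in I}p_ip'_{i+\tau},\qquad
\Bigl\langle\mu_e,\bigcup_{A\subseteq T_e}\mu_A\Bigr\rangle=2(\#I)^2+\sum_{p\in T_e}(p-1).
\]
\item[(c)] Every part of color $(e,a,a')$ is coprime to every part of color $(A,x)$ whenever $A$ is a left block and $x\neq a$, or $A$ is a right block and $x\neq a'$.
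\end{enumerate}
The parts of $\mu$ are pairwise coprime exactly when $\ip\mu\mu=|\mu|+c(\mu)(c(\mu)-1)$. Every part of $\mu$ is coprime to every part of $\nu$ exactly when $\ip\mu\nu=c(\mu)c(\nu)$. By additivity, goodness therefore depends only on the signature. Conditions (a) and (b) also fix the total size $B$, which is polynomial in $L$. Lemma~\ref{lem:colors} thus computes the sum of $\prod_i1/z_{\mu^i}$ over all good colored partitions. We now determine these partitions.

\emph{Condition (a) forces $\mu_A=A$.} Any $m$ pairwise coprime odd integers greater than $1$ have distinct least prime factors. Their sum is therefore at least $\pi_1+\dots+\pi_m$, with equality only if they are these primes. Apply this to the union of the $\mu_A$ over each initial segment of blocks, and take differences. In particular, the colors assign a letter $a_i$ to each $p_i$ and a letter $a'_i$ to each $p'_i$.

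\emph{Condition (b) forces $\mu_e=\{p_ip'_{i+\tau}:i\in I\}$.} Let $n_p$ be the number of parts of $\mu_e$ divisible by $p\in T_e$. Pairwise coprimality gives $n_p\leq1$, and
\[
\ip{\mu_e}{T_e}=2(\#I)^2+\sum_{p\in T_e}(p-1)\,n_p .
\]
So $n_p=1$ for all $p\in T_e$. By \eqref{eq:window}, a part divisible by three primes of $T_e$ would exceed $|\mu_e|$. There are $\#I$ parts and $2\,\#I$ primes, so each part is divisible by exactly two of them. This defines a pairing of $T_e$, and $|\mu_e|$ is at least the sum of the products of its pairs.

That sum has a unique minimizer, which pairs the smallest element with the largest, the second smallest with the second largest, and so on. Indeed, suppose that the smallest element $x$ is paired with $y$ and the largest element $z\neq y$ is paired with $y'$. Exchanging partners lowers the sum by
\[
(xy+zy')-(xz+yy')=(z-y)(y'-x)>0,
\]
and the assertion follows by induction. In $T_e$, the minimizing pairs are $\{p_i,p'_{i+\tau}\}$ for $i\in I$. Condition (b) says that $|\mu_e|$ equals the minimum. Hence the pairing is this one, and each part equals the product of its pair.

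\emph{Condition (c) checks the constraints.} It now says precisely that the part $p_ip'_{i+\tau}$ of $\mu_e$ has color $(e,a_i,a'_{i+\tau})$. This color exists only if $(a_i,a'_{i+\tau})\in H$. The added constraint gives $a_i=a'_i$ for all $i$, so $a_1\cdots a_L$ is a solution. Conversely, a solution determines the color of every part, and the resulting colored partition satisfies (a)--(c). Good colored partitions are thus in bijection with solutions.

No color class of a good partition has a repeated part. Hence $\prod_iz_{\mu^i}$ is the product of all parts, namely
\[
\Pi=\prod_{j=1}^{N+2L}\pi_j\cdot\prod_{e=(I,\tau,H)}\ \prod_{i\in I}p_ip'_{i+\tau},
\]
which does not depend on the solution. Multiplying the computed sum by $\Pi$ gives the number of solutions.
\end{proof}

\subsubsection{Completing the Reduction}\label{sec:finish}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $g\in\PPone$. The usual simulation of several tapes by one preserves the number of accepting paths. So $g$ counts the accepting paths of a machine with one two-way infinite tape, all of whose branches on input $1^n$ reach an accepting or rejecting state within $T=T(n)\geq n$ steps, for a polynomial $T$. For each halting state and scanned symbol, add exactly one rule that changes nothing. Then $g(n)$ is the number of legal sequences of rules $\delta_0,\dots,\delta_T$ from the initial configuration in which $\delta_T$ is a rule of the accepting state.

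Put $m=2T+3$, and let the head start in cell $T+2$. Represent time $t$ by the contents of cells $1,\dots,m$, with the scanned symbol replaced by the rule $\delta_t$. Concatenate these rows into a word $x_1\cdots x_L$ with $L=(T+1)m$, and let $x_0$ and $x_{L+1}$ be blank.

For three consecutive entries containing at most one rule, let $\mathrm{Next}(x,y,z)$ be the set of possible entries of the middle cell one step later. If the head is then elsewhere, this set contains only the cell's new tape symbol. Otherwise it consists of all rules applicable to the new state and that symbol. Let the set be empty for triples containing several rules. The accepting sequences correspond bijectively to the words with the following properties:
\begin{enumerate}
\item[(i)] the first row consists of $T+1$ blanks, a rule for the initial state and the symbol $1$, then $n-1$ ones, and then blanks;
\item[(ii)] $x_{i+m}\in\mathrm{Next}(x_{i-1},x_i,x_{i+1})$ for $1\leq i\leq L-m$;
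\item[(iii)] every rule in the last row is a rule of the accepting state.
\end{enumerate}
This follows by induction along the word. Before time $T$, the head and the nonblank symbols stay within cells $3,\dots,m-2$. Hence the triples in (ii) that cross a row boundary are blank, and (ii) says exactly that each row is a legal successor of the previous one.

Now take the triples $a_i=(x_{i-1},x_i,x_{i+1})$ as letters. Their overlap is one constraint of shift $1$, and (ii) is one constraint of shift $m$. Conditions (i) and (iii), together with the blanks $x_0$ and $x_{L+1}$, are a bounded number of constraints of shift $0$. We obtain a word system of polynomial length with exactly $g(n)$ solutions. Its alphabet and the bound on its number of constraints depend only on the machine. By Lemma~\ref{lem:words}, $g(n)$ is computable in polynomial time with oracle access to $U$.
\end{proof}

\begin{thebibliography}{99}

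\bibitem[Beame et~al.(2015)]{beame2015}
P.~Beame, G.~Van den Broeck, E.~Gribkoff, and D.~Suciu.
Symmetric weighted first-order model counting.
In \emph{Proceedings of PODS}, pages 313--328, 2015.

\bibitem[Book(1974)]{book1974}
R.~V. Book.
Tally languages and complexity classes.
\emph{Information and Control}, 26:186--193, 1974.

\bibitem[Flajolet and Sedgewick(2009)]{flajolet2009}
P.~Flajolet and R.~Sedgewick.
\emph{Analytic Combinatorics}.
Cambridge University Press, 2009.

\bibitem[Goldberg(1993)]{goldberg1993}
L.~A. Goldberg.
Automating P\'olya theory: the computational complexity of the cycle index polynomial.
\emph{Information and Computation}, 105:268--288, 1993.

\bibitem[Goldberg and Jerrum(2000)]{goldberg2000}
L.~A. Goldberg and M.~Jerrum.
Counting unlabelled subtrees of a tree is \#P-complete.
\emph{LMS Journal of Computation and Mathematics}, 3:117--124, 2000.

\bibitem[Gurevich and Shelah(2003)]{gurevich2003}
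Y.~Gurevich and S.~Shelah.
Spectra of monadic second-order formulas with one unary function.
In \emph{Proceedings of LICS}, 2003. arXiv:math/0404150.

\bibitem[Harary and Palmer(1973)]{harary1973}
F.~Harary and E.~M. Palmer.
\emph{Graphical Enumeration}.
Academic Press, 1973.

\bibitem[Klazar(2018)]{klazar2018}
M.~Klazar.
What is an answer? Remarks, results and problems on PIO formulas in combinatorial enumeration, part~I.
arXiv:1808.08449, 2018.

\bibitem[Kuang et~al.(2025)]{kuang2025}
Q.~Kuang, V.~K\r{u}la, O.~Ku\v{z}elka, Y.~Wang, and Y.~Wang.
Weighted first order model counting for two-variable logic with axioms on two relations.
arXiv:2508.11515, 2025.

\bibitem[Ku\v{z}elka(2021)]{kuzelka2021}
O.~Ku\v{z}elka.
Weighted first-order model counting in the two-variable fragment with counting quantifiers.
\emph{Journal of Artificial Intelligence Research}, 70:1281--1307, 2021.

\bibitem[Ku\v{z}elka(2026)]{kuzelka2026}
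O.~Ku\v{z}elka.
Unary functions, automorphisms, and unlabeled first-order model counting.
arXiv:2608.30580, 2026.

\bibitem[Makowsky(2004)]{makowsky2004}
J.~A. Makowsky.
Algorithmic uses of the Feferman--Vaught theorem.
\emph{Annals of Pure and Applied Logic}, 126:159--213, 2004.

\bibitem[Oberschelp(1967)]{oberschelp1967}
W.~Oberschelp.
Kombinatorische Anzahlbestimmungen in Relationen.
\emph{Mathematische Annalen}, 174:53--78, 1967.

\bibitem[Pak(2018)]{pak2018}
I.~Pak.
Complexity problems in enumerative combinatorics.
In \emph{Proceedings of the International Congress of Mathematicians}, 2018. Expanded version: arXiv:1803.06636.

\bibitem[Pak(2024)]{pak2024}
I.~Pak.
What is a combinatorial interpretation?
In \emph{Open Problems in Algebraic Combinatorics}, pages 191--260. American Mathematical Society, 2024.

\bibitem[Sun(2026)]{sun2026}
M.~Sun.
Counting unlabeled chordal graphs by equivariant evaporation.
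arXiv:2607.02613, 2026.

\bibitem[Valiant(1979)]{valiant1979}
L.~G. Valiant.
The complexity of enumeration and reliability problems.
\emph{SIAM Journal on Computing}, 8(3):410--421, 1979.

\bibitem[Van den Broeck et~al.(2014)]{vandenbroeck2014}
G.~Van den Broeck, W.~Meert, and A.~Darwiche.
Skolemization for weighted first-order model counting.
In \emph{Proceedings of KR}, 2014.

\bibitem[Wilf(1982)]{wilf1982}
H.~S. Wilf.
What is an answer?
\emph{The American Mathematical Monthly}, 89(5):289--292, 1982.

\bibitem[Woods(1997)]{woods1997}
A.~R. Woods.
Counting finite models.
\emph{The Journal of Symbolic Logic}, 62(3):925--949, 1997.

\bibitem[Wright(1969)]{wright1969}
E.~M. Wright.
The number of graphs on many unlabelled nodes.
\emph{Mathematische Annalen}, 183:250--253, 1969.

\end{thebibliography}

\end{document}
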